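\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{ques}{Question}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}
\title[Connectivity of bounded orbits]{The set of bounded orbits of a diagonal flow is usually path-connected}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{sec:intro}
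Throughout, $G$ is a connected semisimple Lie group with finite center and no compact factors, and $\Gamma$ is an irreducible lattice such that $X=G/\Gamma$ is not compact. A \emph{diagonal flow} on $X$ is the action of a one-parameter group $a_t=\exp(t\lambda)$, where $\lambda\neq0$ and $\operatorname{ad}\lambda$ is diagonalizable over $\RR$. The basic example is a group of diagonal matrices acting on $SL_n(\RR)/SL_n(\ZZ)$.

We study the sets
\[ B=\{x: \{a_tx\}_{t\in\RR}\text{ is bounded}\},\qquad
   B^+=\{x: \{a_tx\}_{t\geq0}\text{ is bounded}\}, \]
where bounded means relatively compact. They generalize the set of badly approximable numbers \cite{dani}. By ergodicity they have measure zero, but they are large in a metric sense:
\begin{thm*}[Kleinbock--Margulis \cite{KM}]
The Hausdorff dimension of $B$ equals $\dim X$.
\end{thm*}
See \cite{AGK} and \cite{wu} for refinements in terms of Schmidt games. The proofs of such results construct Cantor sets, and in the classical examples this is unavoidable: badly approximable numbers and vectors miss all rational hyperplanes, so they form totally disconnected sets. The analogous sets in Teichm\"uller dynamics behave differently.
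\begin{thm*}[Chaika--Hensel \cite{CH1}, \cite{CH2}]
The uniquely ergodic interval exchanges with a given non-degenerate permutation on at least $4$ symbols form a path-connected set. So do the cobounded foliations on a closed surface of genus at least $5$.
\end{thm*}
Question~3 of \cite{CH1} asks if $B$ is path-connected for some diagonal flow on $SL_4(\RR)/SL_4(\ZZ)$. We decide path-connectivity for every $G$, $\Gamma$ and $a_t$, and we find the exact degree up to which $B$ has the homotopy groups of $X$.

The answer is governed by one integer. Call a proper parabolic subgroup $Q$ of $G$ \emph{rational} if $\Gamma$ meets its unipotent radical $N_Q$ in a lattice. Let $v_Q\in\bigwedge^{\dim N_Q}\fg$ be the product of a basis of the Lie algebra of $N_Q$, and put
\[ c=\min_Q\ \operatorname{codim}\{g\in G: a_tgv_Q\to0\text{ as }t\to+\infty\}, \]
where $Q$ runs over the maximal rational parabolic subgroups. This is the least codimension of the obvious families of divergent orbits. It is a positive integer, and Lemma~\ref{lem:formula} expresses it in terms of roots.

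Recall that a pair $(U,U')$ is \emph{$k$-connected} if for $0\leq j\leq k$ every map $(D^j,\partial D^j)\to(U,U')$ is homotopic, relative to $\partial D^j$, to a map into $U'$. Our main result is
\begin{thm}\label{thm:main}
Let $\cB$ be either $B$ or $B^+$.
\begin{enumerate}
\item For every open $U\subset X$ the pair $(U,U\cap\cB)$ is $(c-1)$-connected. In particular $\pi_k(\cB)\to\pi_k(X)$ is bijective for $k\leq c-2$ and surjective for $k=c-1$, and $\cB$ is locally $(c-2)$-connected.
\item If $c\geq2$, then every nonempty open subset of $X$ contains a singular $(c-1)$-sphere in $\cB$ which is null-homotopic in $X$ but not in $\cB$. If $c=1$, then $\cB$ has uncountably many path components.
\end{enumerate}
\end{thm}
Thus $\cB$ is path-connected exactly when $c\geq2$, and then it is locally path-connected as well. For the space of lattices there is a closed formula.
\begin{thm}\label{thm:sln}
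Let $X=SL_n(\RR)/SL_n(\ZZ)$ and $\lambda=\diag(\lambda_1,\dots,\lambda_n)$ with $\lambda_1\geq\dots\geq\lambda_n$. Then
\[ c=\min\bigl(\#\{i:\lambda_i\geq0\},\ \#\{i:\lambda_i\leq0\}\bigr). \]
Hence $B$ is path-connected if and only if $\lambda_2\geq0\geq\lambda_{n-1}$.
\end{thm}
For $n=4$ this is a set of flows with nonempty interior, so the question of Chaika and Hensel has a positive answer. For $n=3$ there is exactly one such flow up to time scaling, namely $\diag(e^t,1,e^{-t})$, and for $n=2$ there is none. Among simple groups, the classical examples turn out to be essentially the only disconnected ones.
\begin{thm}\label{thm:simple}
Suppose that $\fg$ is simple. Then $B$ and $B^+$ are path-connected, with exactly the following exceptions.
\begin{enumerate}[i)]
\item $\fg\cong\mathfrak{sl}_2(\RR)$.
\item For some $n\geq3$, an isomorphism $\Ad G\cong PSL_n(\RR)$ makes $\Ad\Gamma$ commensurable with $PSL_n(\ZZ)$, and $\lambda_2<0$ or $\lambda_{n-1}>0$.
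\end{enumerate}
Moreover, if the real root system has type $B_d$, $C_d$ or $BC_d$, then $c\geq d$ for every lattice and every flow.
\end{thm}
Behind these results is an approximation theorem. Call a subset $S\subset X$ \emph{uniformly bounded} if $\{a_tx:t\in\RR,\ x\in S\}$ is bounded, and \emph{uniformly forward bounded} if this holds with $t\geq0$. Dimension of a compact metric space means covering dimension.
\begin{thm}\label{thm:approx}
Let $Z$ be a compact metric space of dimension at most $c-1$, and let $f:Z\to X$ be continuous. Let $A\subset Z$ be closed, possibly empty, with $f(A)$ uniformly bounded. Then there are continuous maps $g:Z\to G$, arbitrarily close to $1$ and equal to $1$ on $A$, such that $\{g(z)f(z):z\in Z\}$ is uniformly bounded.
\end{thm}

\subsection*{Outline of proof}
An orbit is unbounded when it makes vectors from a certain discrete set arbitrarily short. Given a family of points of dimension less than $c$, we flow for a fixed time and look for vectors which are in danger of becoming too short. We then move the family in the expanding horospherical subgroup, so that each such vector acquires a definite component which the flow does not contract. The set to be avoided has codimension at least $c$, so general position allows this. We repeat the step forever. Seen from time zero, the moves decay geometrically.

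There are three difficulties. First, the family gets more complicated at every step, whereas general position has to provide the same margin each time. We achieve this by pushing the family into one fixed polyhedron in a flag manifold. Second, in higher rank many vectors can be short at once. Suitable thresholds leave at most one dangerous line for each type of cusp. Third, the component which we create may have weight zero, so a short vector need never grow again. This cannot be avoided, for instance for $\diag(e^t,1,e^{-t})$. We therefore do not try to make vectors grow. Only the move made when a vector first becomes dangerous is needed for that vector, because all later moves together are too small to undo it.

Several of these ideas have precedents. Perturbing a family at successive times to keep its orbits out of a given set goes back to Hancock \cite{hancock} and Przytycki \cite{przytycki} for Anosov diffeomorphisms. Related topological constructions of geodesics in rank one are due to Schroeder \cite{schroeder} and Buyalo--Schroeder \cite{BS}. The choice of thresholds is the one familiar from recurrence estimates such as \cite{EM}. The sets which define $c$ are the unstable Schubert varieties studied by Yang \cite{yang} and de Saxc\'e \cite{saxce}. Particular continua of bounded orbits arise from anisotropic forms, see Hines \cite{hines}. The connectivity statements are modelled on \cite{CH1} and on Gabai's work on ending laminations \cite{gabai}, although the proofs are independent of theirs.

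\medskip
Section~\ref{sec:reduction} extracts what we need from reduction theory, and Section~\ref{sec:unstable} describes the sets to be avoided. A single move is constructed in Section~\ref{sec:position} and iterated in Section~\ref{sec:perturb}. Section~\ref{sec:connect} proves the first part of Theorem~\ref{thm:main}, and Section~\ref{sec:link} proves the second part for $c\geq2$. Section~\ref{sec:compute} treats $c=1$ and proves Theorems~\ref{thm:sln} and~\ref{thm:simple}.

\subsection*{Questions}
Our moves use the whole expanding horospherical subgroup. This covers badly approximable matrices with equal weights (see Section~\ref{sec:link}), but with unequal weights the matrices form a smaller group.
\begin{ques}
What is the degree of connectivity of the set of weighted badly approximable $m\times n$ matrices?
\end{ques}
The compact set produced by Theorem~\ref{thm:approx} depends on $f$.
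\begin{ques}
If $c\geq2$, is there a compact set in $X$ such that the points whose forward orbit eventually stays in it form a path-connected set?
\end{ques}
\begin{ques}
What replaces $c$ for a flow which also has a unipotent part?
\end{ques}

\section{Cusps and Reduction Theory}\label{sec:reduction}
Fix a Cartan decomposition $\fg=\mathfrak{k}\oplus\mathfrak{p}$ with $\lambda\in\mathfrak{p}$, and let $K$ be the corresponding maximal compact subgroup. We use the associated Euclidean norm $|\cdot|$ on $\fg$ and its exterior powers. It is $K$-invariant, and the eigenspaces of $a_t$ are orthogonal. The group $G$ acts on these spaces through $\Ad$.

If $\Lambda$ is a $\Gamma$-invariant set of vectors and $x=g\Gamma$, we write $\Lambda(x)=g\Lambda$.

\begin{prop}\label{prop:reduction}
There are maximal rational parabolic subgroups $Q_1,\dots,Q_r$ such that every maximal rational parabolic subgroup, and every subgroup opposite to one, is conjugate in $G$ to some $Q_i$. Put
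\[ v_i=v_{Q_i},\qquad V_i=\textstyle\bigwedge^{\dim N_{Q_i}}\fg,\qquad F_i=G[v_i]\subset\PP(V_i). \]
There are numbers $\theta_i>0$ and nonempty $\Gamma$-invariant sets $\Lambda_i\subset V_i\setminus\{0\}$ with the following properties.
\begin{description}
\item[Discreteness] A bounded subset of $V_i$ contains only finitely many elements of $\Lambda_i$. Every $v\in\Lambda_i$ satisfies $[v]\in F_i$.
\item[Compactness] A set $S\subset X$ is bounded if and only if $|v|$ is bounded away from $0$ for $v\in\bigcup_{x\in S}\bigcup_i\Lambda_i(x)$.
\item[Uniqueness] For every $M\geq1$ and all sufficiently large $R$, depending on $M$, the following holds. If $x\in X$ satisfies
\[ |v|\geq M^{-1}e^{-R\theta_j}\qquad\text{for all $j$ and all }v\in\Lambda_j(x), \]
then for each $i$ all $v\in\Lambda_i(x)$ with $|v|\leq Me^{-R\theta_i}$ lie on one line.
\end{description}
\end{prop}
\begin{proof}
Dividing by the center, we may assume that $G=\Ad G$.

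\smallskip
\textbf{Case 1:} $G$ has real rank one. All proper parabolic subgroups are conjugate, and we take $r=1$ and $\theta_1=1$. By Garland--Raghunathan \cite{GR}, the symmetric space contains a $\Gamma$-invariant family of disjoint open horoballs whose centers have rational stabilizers, with $\Gamma$ acting cocompactly on the complement. The action stays cocompact if all horoballs are shrunk by the same amount.

Let $o$ be the point fixed by $K$. If $[v]\in F_1$, then $\{g^{-1}o:|gv|<1\}$ is a horoball. Let $\Lambda_1$ consist of those $v$ for which this horoball belongs to the family. The three properties say that the family is locally finite, cocompact and disjoint.

\smallskip
\textbf{Case 2:} $G$ has higher rank. By Margulis' arithmeticity theorem and the assumption that $X$ is not compact, $G=\bG(\RR)^0$ for an adjoint $\QQ$-simple group $\bG$, and $\Gamma$ is an arithmetic subgroup of $\bG(\QQ)$ (see \cite{margulis}, \cite{morris}). The rational parabolic subgroups are those defined over $\QQ$.

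Choose a maximal $\QQ$-split torus, with real Lie algebra $\mathfrak{s}$, and simple $\QQ$-roots $\alpha_1,\dots,\alpha_r$. Let $Q_i$ be the standard maximal parabolic subgroup whose Levi factor omits $\alpha_i$, and choose $v_i$ rational. Real flag manifolds are connected, so $\bG(\RR)[v_i]=G[v_i]$. The first assertion of the proposition follows, since a parabolic $\QQ$-subgroup has an opposite defined over $\QQ$.

The weight $\chi_i\in\mathfrak{s}^*$ of $v_i$ is a sum of positive roots. It is invariant under the Weyl group of the Levi factor, so it is orthogonal to $\alpha_j$ for $j\neq i$. Hence $(\chi_i,\alpha_i)>0$, and $\alpha_i$ occurs in $\chi_i$ with positive coefficient. Pairing with the simple roots gives
\begin{equation}\label{eq:cartan}
\alpha_i=\sum_jm_{ij}\chi_j,\qquad m_{ij}=\frac{(\alpha_i,\alpha_j)}{(\chi_j,\alpha_j)}.
\end{equation}
Thus $m_{ii}>0$ and $m_{ij}\leq0$ for $j\neq i$. Define $\zeta\in\mathfrak{s}$ by $\alpha_j(\zeta)=1$ for all $j$, and put $\theta_j=\chi_j(\zeta)>0$. Then $\sum_jm_{ij}\theta_j=1$ for every $i$.

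We use Siegel sets in the following form \cite[\S\S12--13]{borel}. There are a compact set $\Omega\subset\bG(\RR)$, a finite set $\Xi\subset\bG(\QQ)$ and a number $\tau$ such that every $g\in G$ can be written as
\[ g=b\exp(\nu)\xi\gamma,\qquad b\in\Omega,\quad \xi\in\Xi,\quad\gamma\in\Gamma,\quad \nu\in\mathfrak{s},\quad\alpha_j(\nu)\leq\tau\text{ for all }j. \]
Put $\Lambda_i=\Gamma\,\Xi^{-1}v_i$. The set $\Xi\Lambda_i$ lies in a finitely generated subgroup of the rational points of $V_i$, and so does $\Lambda_i$. This gives Discreteness. It also shows that the nonzero weight components of elements of $\Xi\Lambda_i$ have norm bounded away from $0$.

The span of the orbit of $v_i$ is generated from $v_i$ by the nilradical opposite to $Q_i$, all of whose roots involve $-\alpha_i$. Hence any $u\in\Xi\Lambda_i$ which is not proportional to $v_i$ has a nonzero component of weight $\chi_i-\alpha_i-\sum_jn_j\alpha_j$ with all $n_j\geq0$. Now $\Lambda_i(g\Gamma)=b\exp(\nu)\xi\Lambda_i$, and $v_i\in\xi\Lambda_i$. It follows that there is a constant $C$, independent of $g$, with
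\begin{equation}\label{eq:min}
\Bigl|\,\log\min_{v\in\Lambda_i(g\Gamma)}|v|-\chi_i(\nu)\Bigr|\leq C,
\end{equation}
and such that
\begin{equation}\label{eq:second}
\log|v|\geq\chi_i(\nu)-\alpha_i(\nu)-C\qquad\text{for }v\in\Lambda_i(g\Gamma)\setminus\RR bv_i.
\end{equation}

If all $\chi_i(\nu)$ are bounded below, then the inequalities $\alpha_j(\nu)\leq\tau$ force all $\alpha_i(\nu)$ to be bounded. With \eqref{eq:min}, this proves one direction of Compactness. The other direction follows from Discreteness.

Finally let $x=g\Gamma$ be as in Uniqueness, and suppose that some $v\in\Lambda_i(x)$ has $|v|\leq Me^{-R\theta_i}$. Put $C'=C+\log M$. By \eqref{eq:min} we have $\chi_j(\nu)\geq-R\theta_j-C'$ for all $j$, and $\chi_i(\nu)\leq-R\theta_i+C'$. The signs in \eqref{eq:cartan} give
\[ \alpha_i(\nu)\leq-R+C'\sum_j|m_{ij}|. \]
By \eqref{eq:second}, the vectors in $\Lambda_i(x)\setminus\RR bv_i$ have norm at least $e^{R-C''}e^{-R\theta_i}$, with $C''$ independent of $R$ and $x$. For large $R$ this exceeds $Me^{-R\theta_i}$.
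\end{proof}

We fix these data from now on. Each $F_i\cong G/Q_i$ is a compact connected analytic manifold. A lattice acts minimally on every flag manifold \cite[Lemma~8.5]{mostow}, so the lines $[v]$, $v\in\Lambda_i$, are dense in $F_i$.

\section{Unstable Sets}\label{sec:unstable}
Write $\fg=\fg^{\leq0}\oplus\fh$, where $\fh$ is the sum of the eigenspaces of $\operatorname{ad}\lambda$ with positive eigenvalue and $\fg^{\leq0}$ is the sum of the others. Let $P^-$ and $H$ be the corresponding connected subgroups. Then $H$ is the expanding horospherical subgroup. It is diffeomorphic to $\fh$, and multiplication $P^-\times H\to G$ is a local diffeomorphism.

\begin{defin}
Let $p$ be the orthogonal projection of $V_i$ onto the sum of the eigenspaces of $\lambda$ with eigenvalue $\geq0$. For $v\neq0$ put $\varphi(v)=|p(v)|/|v|$, which we also regard as a function on $\PP(V_i)$. The \emph{unstable set} is
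\[ Y_i=\{w\in F_i:\varphi(w)=0\}. \]
\end{defin}
Orthogonality of the eigenspaces gives
\begin{equation}\label{eq:protect}
|a_tv|\geq\varphi(v)|v|\qquad\text{for all }t\geq0.
\end{equation}
Moreover $a_tv\to0$ exactly when $\varphi(v)=0$. Since $g\mapsto g[v_i]$ is a submersion onto $F_i$, we have $c=\min_i\operatorname{codim}Y_i$. Each $Y_i$ is a closed $P^-$-invariant analytic subset of $F_i$. By Compactness,
\begin{equation}\label{eq:avoid}
g\Gamma\in B^+\ \Longrightarrow\ g[v]\notin Y_i\quad\text{for all $i$ and all }v\in\Lambda_i.
\end{equation}

Choose a maximal abelian subspace $\fa\subset\mathfrak{p}$ containing $\lambda$. Let $\Sigma$ be its root system, with multiplicities $m_\beta$ and Weyl group $W$. Choose positive roots $\Sigma^+$ with $\beta(\lambda)\geq0$ for all $\beta\in\Sigma^+$. Each $Q_i$ is conjugate to a unique parabolic subgroup which is standard for $\Sigma^+$. Let $\mu_i\in\fa^*$ be the sum, with multiplicities, of the roots in the nilradical of this standard subgroup. It is a dominant weight, and it is orthogonal to a simple root exactly when that root belongs to the Levi factor. For $\eta\in\fa^*$ put
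\[ \ell(\eta)=\sum_{\beta\in\Sigma^+,\ (\eta,\beta)<0}m_\beta. \]

\begin{lem}\label{lem:formula}
Each $Y_i$ is a finite union of submanifolds of codimension at least $c$, and
\[ c=\min\{\ell(\eta):\eta\in W\mu_1\cup\dots\cup W\mu_r,\ \eta(\lambda)<0\}. \]
We have $1\leq c<\infty$, and $c$ does not change if $\lambda$ is replaced by $-\lambda$.
\end{lem}
\begin{proof}
Let $N^-$ be the unipotent subgroup defined by the negative roots. The Bruhat decomposition (see e.g.\ \cite{DKV}) says that $F_i$ is the disjoint union of cells $N^-[u_\eta]$, $\eta\in W\mu_i$, where $u_\eta$ is a vector of weight $\eta$. The tangent space of $F_i$ at $[u_\eta]$ is the sum of the root spaces with $(\eta,\beta)<0$. Those with $\beta$ negative are tangent to the cell, so the cell has codimension $\ell(\eta)$.

For $n\in N^-$, the vector $nu_\eta$ is the sum of $u_\eta$ and vectors of other weights $\eta'$ with $\eta'(\lambda)\leq\eta(\lambda)$. So the cell lies in $Y_i$ if $\eta(\lambda)<0$, and it misses $Y_i$ otherwise. This proves the first two claims.

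The only $\eta\in W\mu_i$ with $\ell(\eta)=0$ is $\mu_i$, and $\mu_i(\lambda)\geq0$. Hence $c\geq1$. By irreducibility of $\Gamma$, the group $Q_i$ contains no simple factor of $G$, so $W\mu_i$ spans $\fa^*$. As the elements of $W\mu_i$ sum to zero, one of them is negative on $\lambda$. Hence $c<\infty$.

Finally, the assertion about opposite subgroups in Proposition~\ref{prop:reduction} shows that $\bigcup_iW\mu_i$ is invariant under $\eta\mapsto-\eta$. The formula is therefore unchanged when $\lambda$ and $\Sigma^+$ are replaced by their negatives.
\end{proof}

Give $H$ the right-invariant Riemannian metric defined by $|\cdot|$, and write $d(h)$ for the distance from $h$ to $1$. Then $d(hh')\leq d(h)+d(h')$. If $\kappa>0$ is the smallest eigenvalue of $\operatorname{ad}\lambda$ on $\fh$, then
\begin{equation}\label{eq:contract}
d(a_{-t}ha_t)\leq e^{-\kappa t}d(h)\qquad\text{for }t\geq0.
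\end{equation}
The function $\varphi$ is Lipschitz on the compact space $\PP(V_i)$. Integrating along paths in $H$, we obtain a constant $L\geq1$ with
\begin{equation}\label{eq:lip}
|\varphi(hv)-\varphi(v)|\leq L\,d(h)\qquad\text{for all }h\in H,\ v\in V_i\setminus\{0\}.
\end{equation}

\section{General Position}\label{sec:position}
The point of the next lemma is that $\delta$ depends neither on the space $Z$ nor on the map $w$.

\begin{lem}\label{lem:one-type}
For every $\rho>0$ there is $\delta>0$ with the following property. Let $Z$ be a compact metric space of dimension at most $c-1$. Let $Z'\subset O\subset Z$ with $Z'$ closed and $O$ open, and let $w:Z'\to F_i$ be continuous. Then there is a continuous map $u:Z\to H$ with $d(u)\leq\rho$, with $u=1$ outside $O$, and with
\[ \varphi(u(z)w(z))\geq\delta\qquad\text{for all }z\in Z'. \]
\end{lem}
\begin{proof}
There are finitely many $i$, so we may fix one and omit it from the notation. Fix a Riemannian metric on $F$. Choose a closed ball $D\subset\fh$ around $0$ with $d\leq\rho$ on $\exp D$, and a compact neighborhood $\Omega$ of $1$ in $P^-$. Every $g\in G$ close enough to $1$ factors continuously as $g=qh$ with $q\in\Omega$ and $h\in\exp D$.

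Apply the inverse function theorem to $(y,\xi)\mapsto(y,\exp(\xi)y)$, where $y\in F$ and $\xi\in\fg$ is orthogonal to the Lie algebra of the stabilizer of $y$. This gives a continuous map $s$ from a neighborhood of the diagonal of $F\times F$ to $G$, with $s(y,y')y=y'$ and $s(y,y)=1$. So there is $\epsilon>0$ such that, whenever $y,y'$ are $2\epsilon$-close, we can write
\[ y'=q(y,y')\,h(y,y')\,y \]
with $q(y,y')\in\Omega$ and $h(y,y')\in\exp D$ depending continuously on $(y,y')$.

Take a smooth triangulation of $F$ with simplices of diameter less than $\epsilon$, and let $\Pi$ be its $(c-1)$-skeleton. For an open simplex $\sigma\subset\Pi$ and a cell $C\subset Y$, the set $\{(g,y)\in G\times\sigma:gy\in C\}$ is a manifold of dimension less than $\dim G$. Its projection to $G$ is a null set. Hence there is $g_0\in G$ which moves all points of $F$ by less than $\epsilon$ and satisfies $g_0\Pi\cap Y=\emptyset$. As $Y$ is $P^-$-invariant, the compact set $\Omega^{-1}g_0\Pi$ also misses $Y$. Let $\delta>0$ be the minimum of $\varphi$ on this set.

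Now let $Z$ and $w$ be given. If $\sigma$ is a closed simplex of dimension at least $c$, then any map from a closed subset of a compact metric space of dimension at most $c-1$ to the sphere $\partial\sigma$ extends to the whole space \cite[Theorem~VI~4]{HW}. We can thus push $w$ out of the interiors of these simplices, starting in the top dimension. The result is a continuous map $w':Z'\to\Pi$ such that $w(z)$ and $w'(z)$ always lie in a common simplex.

Put $u(z)=h(w(z),g_0w'(z))$ for $z\in Z'$. Then $u(z)w(z)\in\Omega^{-1}g_0\Pi$, so $\varphi(u(z)w(z))\geq\delta$. Finally, extend $\log u$ to a map $Z\to D$ by Tietze's theorem, and multiply it by a function $Z\to[0,1]$ which is $1$ on $Z'$ and $0$ outside $O$.
\end{proof}

\begin{prop}\label{prop:move}
There is $\delta\in(0,1]$, depending only on $G$, $\Gamma$ and $\lambda$, with the following property. Let $Z$ be a compact metric space of dimension at most $c-1$, and let $O\subset Z$ be open. For $i=1,\dots,r$ let $Z_i\subset O$ be compact and let $w_i:Z_i\to F_i$ be continuous. Then there is a continuous map $u:Z\to H$ with $d(u)\leq1$, with $u=1$ outside $O$, and with $\varphi(u(z)w_i(z))\geq\delta$ for all $i$ and all $z\in Z_i$.
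\end{prop}
\begin{proof}
Put $\rho_1=1/2$. Given $\rho_i$, let $\delta_i\leq1$ be provided by Lemma~\ref{lem:one-type}, and put $\rho_{i+1}=\min(\rho_i/2,\delta_i/4L)$. Construct $u_1,\dots,u_r$ in turn, applying the lemma with $\rho_i$ to the map $u_{i-1}\cdots u_1w_i$. Let $u=u_r\cdots u_1$. Then $d(u)\leq\sum\rho_i\leq1$, and $d(u_r\cdots u_{i+1})\leq\delta_i/2L$. By \eqref{eq:lip} we have $\varphi(uw_i)\geq\delta_i/2$ on $Z_i$. Take $\delta=\min_i\delta_i/2$.
\end{proof}

\section{Perturbing Families}\label{sec:perturb}
We first prove a one-sided version of Theorem~\ref{thm:approx}.

\begin{prop}\label{prop:forward}
Let $Z$ be a compact metric space of dimension at most $c-1$, let $f:Z\to X$ be continuous, and let $\epsilon>0$. Let $A\subset Z$ be closed with $f(A)$ uniformly forward bounded. Then there is a continuous map $h:Z\to H$ with $d(h)\leq\epsilon$ and $h=1$ on $A$, such that $\{h(z)f(z):z\in Z\}$ is uniformly forward bounded.
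\end{prop}
\begin{proof}
\textbf{Step 1: Constants.} We choose them in the following order. Let $\delta$ be as in Proposition~\ref{prop:move}. Choose $T>0$ with
\begin{equation}\label{eq:T}
\sum_{j\geq1}e^{-\kappa jT}\leq\frac{\delta}{2L}.
\end{equation}
Note that the right hand side is less than $1$. Choose $E\geq1$ so that
\[ |yv|\geq E^{-1}|v|\quad\text{and}\quad|a_Tyv|\geq E^{-1}|v| \]
for all $i$, all $v\in V_i$ and all $y\in H$ with $d(y)\leq2$. Put $M=2E/\delta$. Choose $t_0\geq0$ with $2e^{-\kappa t_0}\leq\epsilon$, and let $t_n=t_0+nT$.

For a number $R$, write $\|v\|=e^{R\theta_i}|v|$ for $v\in V_i$. The set
\[ S=a_{t_0}f(Z)\cup\bigcup_{t\geq0}a_tf(A) \]
is bounded. We can therefore choose $R$ so large that Uniqueness holds for $M$, and so that
\begin{equation}\label{eq:start}
\|v\|\geq2E\qquad\text{for all $x\in S$, all $i$ and all }v\in\Lambda_i(x).
\end{equation}
Call a vector \emph{dangerous} if $\|v\|\leq E$.

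\smallskip
\textbf{Step 2: The induction.} We construct continuous maps $x_n:Z\to X$ and $u_n:Z\to H$ with $d(u_n)\leq1$ and
\[ x_0=a_{t_0}f,\qquad x_{n+1}=a_Tu_nx_n. \]
They will have the following properties, for all $z\in Z$ and all $i$.
\begin{enumerate}
\item[$(\mathrm{a}_n)$] Every $v\in\Lambda_i(x_n(z))$ has $\|v\|\geq1/M$.
\item[$(\mathrm{b}_n)$] Every dangerous $v\in\Lambda_i(x_n(z))$ has $\varphi(u_n(z)v)\geq\delta$.
\item[$(\mathrm{c}_n)$] If $x_n(z)\in S$, then $u_n(z)=1$.
\end{enumerate}

Suppose that $x_n$ is defined and satisfies $(\mathrm{a}_n)$. Let $Z_i$ be the set of $z$ for which $\Lambda_i(x_n(z))$ contains a dangerous vector. Since $E\leq M$, Uniqueness shows that all these vectors span the same line $w_i(z)\in F_i$.

The set $Z_i$ is closed and $w_i$ is continuous. Indeed, let $z_k\to z$ with $z_k\in Z_i$, and write $x_n(z_k)=g_k\Gamma$ with $g_k\to g$. If $g_kv'_k$ is dangerous and $v'_k\in\Lambda_i$, then the $v'_k$ lie in a finite set by Discreteness. Along any subsequence on which $v'_k=v'$ is constant, the limit $gv'$ is a dangerous vector of $\Lambda_i(x_n(z))$.

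Let $O$ be the open set of those $z$ for which some $\Lambda_i(x_n(z))$ contains a vector with $\|v\|<2E$. It contains all $Z_i$. Proposition~\ref{prop:move} now provides $u_n$ satisfying $(\mathrm{b}_n)$, and $(\mathrm{c}_n)$ holds by \eqref{eq:start}.

\smallskip
\textbf{Step 3: Verifying $(\mathrm{a}_n)$.} Assume that $(\mathrm{b}_m)$ holds for all $m<n$. Fix $z$ and suppress it from the notation. Every element of $\Lambda_i(x_n)$ is the last term of a sequence
\[ v^0,v^1,\dots,v^n,\qquad v^m\in\Lambda_i(x_m),\qquad v^{m+1}=a_Tu_mv^m. \]
If none of these vectors is dangerous, there is nothing to show. Otherwise let $v^m$ be the first dangerous one. By \eqref{eq:start} we have $m\geq1$, and thus
\[ \|v^m\|\geq\|v^{m-1}\|/E>1. \]
If $m=n$ we are done. If $m<n$, then $v^n=a_{(n-m)T}\,y\,u_mv^m$, where $y$ is the product, from right to left, of the elements
\[ a_{-jT}u_{m+j}a_{jT},\qquad j=1,\dots,n-m-1. \]
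By \eqref{eq:contract} and \eqref{eq:T} we have $d(y)\leq\delta/2L$. So $(\mathrm{b}_m)$ and \eqref{eq:lip} give $\varphi(yu_mv^m)\geq\delta/2$. Since $d(yu_m)\leq2$, we also have $\|yu_mv^m\|\geq1/E$. By \eqref{eq:protect},
\[ \|v^n\|\geq\frac{\delta}{2E}=\frac1M. \]
This completes the induction.

\smallskip
\textbf{Step 4: The limit.} Put $h_0=1$ and $h_{n+1}=(a_{-t_n}u_na_{t_n})h_n$, so that $x_n=a_{t_n}h_nf$. By \eqref{eq:contract}, the distance from $h_n$ to $h_{n+1}$ is at most $e^{-\kappa t_n}$. Hence the $h_n$ converge uniformly to a continuous map $h$ with $d(h)\leq2e^{-\kappa t_0}\leq\epsilon$. For $z\in A$, induction using $(\mathrm{c}_n)$ gives $x_n(z)=a_{t_n}f(z)$ and $u_n(z)=1$ for all $n$. So $h=1$ on $A$.

Finally, $a_{t_n}hf=y_nx_n$, where $y_n=a_{t_n}hh_n^{-1}a_{-t_n}$ is the infinite product of the elements $a_{-jT}u_{n+j}a_{jT}$, $j\geq0$. Thus $d(y_n)\leq2$. By $(\mathrm{a}_n)$ and Compactness, all points $x_n(z)$ lie in one compact set. The same is then true for the points $a_{t_n}h(z)f(z)$, and hence for the points $a_th(z)f(z)$ with $t\geq0$.
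\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Apply Proposition~\ref{prop:forward} to obtain $h$. The reversed flow has the same constant $c$ by Lemma~\ref{lem:formula}, and $hf=f$ on $A$. So we may apply the proposition again, to the reversed flow and the map $hf$. This gives a small map $h^-$ into the contracting horospherical subgroup, equal to $1$ on $A$, such that the points $a_th^-hf$, $t\leq0$, stay in a compact set. For $t\geq0$ we have
\[ a_th^-hf=(a_th^-a_{-t})\,a_thf, \]
and the first factor is bounded. So $g=h^-h$ has the required properties.
\end{proof}

\section{Connecting bounded orbits}\label{sec:connect}
A compact subset of $B$ need not be uniformly bounded. We therefore cannot apply Theorem~\ref{thm:approx} directly to a disc with boundary in $B$, and we work one simplex at a time instead.

\begin{proof}[Proof of Theorem~\ref{thm:main}, part (1)]
Let $k\leq c-1$ and let $f:(D^k,\partial D^k)\to(U,U\cap\cB)$. We will find a continuous map $g:D^k\to G$, arbitrarily close to $1$ and equal to $1$ on $\partial D^k$, such that $gf$ maps the open disc into $B$. This suffices. Indeed $B\subset\cB$, and for small $g$ the homotopy $\exp(s\log g)f$, $s\in[0,1]$, stays in $U$.

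Choose a locally finite triangulation of the open disc. We construct maps $f=f_0,f_1,\dots,f_{k+1}$, all equal to $f$ on $\partial D^k$, such that $f_j(\sigma)$ is uniformly bounded for every closed simplex $\sigma$ of dimension less than $j$.

Suppose that $f_j$ is given, and enumerate the $j$-simplices as $\sigma_1,\sigma_2,\dots$. Fix a small $\epsilon>0$. The boundary of $\sigma_m$ is a finite union of simplices of lower dimension, so $f_j(\partial\sigma_m)$ is uniformly bounded. Theorem~\ref{thm:approx} gives a map $\sigma_m\to G$, equal to $1$ on $\partial\sigma_m$ and with logarithm of norm at most $\epsilon/m$, which moves $f_j(\sigma_m)$ to a uniformly bounded set.

Together with the constant $1$ on $\partial D^k$, these maps define a map $g_j$ on the union of $\partial D^k$ and the $j$-skeleton. This union is closed in $D^k$. The map $g_j$ is continuous on it, because a sequence converging to $\partial D^k$ leaves every finite union of simplices. Extend $\log g_j$ to $D^k$ with norm at most $\epsilon$, and put $f_{j+1}=g_jf_j$. In the end, $g=g_k\cdots g_0$ is as required.

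The statement on homotopy groups follows by taking $U=X$. If $U$ is an open ball, it follows that $U\cap\cB$ is $(c-2)$-connected, which is the local statement.
\end{proof}

\section{Linking Spheres}\label{sec:link}
Fix $i$ with $\operatorname{codim}Y_i=c$, and omit it from the notation. Let $Y^\circ$ be the set of points near which $Y$ is a submanifold of codimension $c$. It is nonempty and $P^-$-invariant.

A closed real analytic subset of an analytic manifold has a fundamental class modulo $2$ \cite{BH}. Its dual is a class in $H^c(F,F\setminus Y;\ZZ/2)$. So every map $(D^c,\partial D^c)\to(F,F\setminus Y)$, and every map $S^c\to F$, has a homotopy invariant intersection number with $Y$ in $\ZZ/2$. This number is $1$ for a disc which meets $Y$ just once, transversally and in $Y^\circ$. For $w\in F$ define $e_w:G\to F$ by $e_w(g)=gw$. Since $F$ is connected, the maps $e_w$ are all homotopic.

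\begin{lem}\label{lem:link}
Let $g_0\in G$ and let $O\subset H$ be nonempty and open. Then there is a disc $\sigma:D^c\to Og_0$ with the following property. If $\sigma'$ is a disc in $G$ which is uniformly close enough to $\sigma$, then $\sigma'|_{\partial D^c}$ does not extend to a map from $D^c$ into $\{g\in G:g\Gamma\in B^+\}$.
\end{lem}
\begin{proof}
Pick $y\in Y^\circ$. The set $\{g^{-1}y:g\in P^-Og_0\}$ is open in $F$, so it contains $w=[v]$ for some $v\in\Lambda$. Thus $h_0g_0w\in Y^\circ$ for some $h_0\in O$. The map $h\mapsto hg_0w$ is transverse to $Y^\circ$ at $h_0$, because $\fg=\fg^{\leq0}\oplus\fh$ and $Y^\circ$ is $P^-$-invariant. Hence there is a small disc $\sigma$ in $Og_0$ with center $h_0g_0$ such that $e_w\circ\sigma$ meets $Y$ only at the center, and transversally.

By density there is also $w'=[v']$ with $v'\in\Lambda$ and $h_0g_0w'\notin Y$. Shrink $\sigma$ so that $e_{w'}\circ\sigma$ misses $Y$. If $\sigma'$ is close enough to $\sigma$, then $e_w\circ\sigma'$ has intersection number $1$ and $e_{w'}\circ\sigma'$ has intersection number $0$.

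Suppose that there is an extension $\sigma''$ as in the statement. By \eqref{eq:avoid}, both $e_w\circ\sigma''$ and $e_{w'}\circ\sigma''$ miss $Y$. Gluing $\sigma'$ to $\sigma''$ gives a map $S^c\to G$ whose compositions with $e_w$ and $e_{w'}$ have different intersection numbers with $Y$. These compositions are homotopic, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part (2), for $c\geq2$]
Let $U\subset X$ be nonempty and open. Choose $g_0$ and $O$ so that $Og_0$ projects into $U$, and let $\sigma$ be as in Lemma~\ref{lem:link}. The sphere $\partial D^c$ has dimension $c-1$. By Theorem~\ref{thm:approx} and Tietze's theorem, there is a disc $\sigma'$ close to $\sigma$ which projects into $U$ and whose boundary projects into $B$.

The projection of this boundary is null-homotopic in $X$. Suppose it bounded a disc in $B^+$. As $\partial D^c$ is connected, that disc would have a lift to $G$ which agrees with $\sigma'$ on $\partial D^c$. This contradicts the lemma.
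\end{proof}

The same arguments work inside a single unstable leaf.
\begin{thm}\label{thm:leaf}
For every $x\in X$, the set $\{h\in H:hx\in B^+\}$ is $(c-2)$-connected but not $(c-1)$-connected.
\end{thm}
\begin{proof}
Repeat the proof in Section~\ref{sec:connect} with Proposition~\ref{prop:forward} in place of Theorem~\ref{thm:approx}. All moves then lie in $H$, and we find that $H$ and the given set form a $(c-1)$-connected pair. As $H$ is contractible, the set is $(c-2)$-connected.

Now write $x=g_0\Gamma$ and take $\sigma$ from Lemma~\ref{lem:link}. By Proposition~\ref{prop:forward} there is a nearby disc in $Hg_0$ whose boundary projects into $B^+$. The lemma shows that this boundary is an essential sphere in the given set.
\end{proof}
For instance, take the flow on $SL_{m+n}(\RR)/SL_{m+n}(\ZZ)$ with $m$ equal positive and $n$ equal negative weights, and let $x$ be the standard lattice. By \cite{dani} the set in Theorem~\ref{thm:leaf} consists of the badly approximable $m\times n$ matrices. Here $c=\min(m,n)$.

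\section{Explicitly computing $c$}\label{sec:compute}
We begin with the space of lattices.

\begin{proof}[Proof of Theorem~\ref{thm:sln}]
Let $n_+$ and $n_-$ be the numbers of positive and of negative $\lambda_j$. The claim is that $c=n-\max(n_+,n_-)$.

The maximal rational parabolic subgroups are the stabilizers of rational subspaces. So the weights $\eta$ in Lemma~\ref{lem:formula} are positive multiples of the functionals $\lambda\mapsto\lambda_I=\sum_{j\in I}\lambda_j$, where $I$ is a proper nonempty subset of $\{1,\dots,n\}$. For such a weight, $\ell(\eta)$ is the number of \emph{inversions} of $I$, that is, of pairs $j<j'$ with $j\notin I$ and $j'\in I$.

The set $\{n-n_-+1\}$ has $\lambda_I<0$ and $n-n_-$ inversions. The complement of $\{n_+\}$ has $\lambda_I<0$ and $n-n_+$ inversions. This gives the upper bound.

Conversely, suppose that $\lambda_I<0$. The positive part of $(\lambda_1,\dots,\lambda_n)$ is a nonnegative combination of the uniform probability vectors on the sets $\{1,\dots,k\}$, $k\leq n_+$. Likewise, the absolute value of the negative part is a nonnegative combination of the uniform probability vectors on the sets $\{n-l+1,\dots,n\}$, $l\leq n_-$. Both parts have the same total mass. Hence there are $k\leq n_+$ and $l\leq n_-$ such that $I$ has smaller density among the first $k$ indices than among the last $l$.

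Let $a$ of the first $k$ indices lie outside $I$, and let $b$ of the last $l$ indices lie in $I$. Then $a/k+b/l>1$. It follows that $a,b\geq1$ and
\[ ab\geq a+b-1\geq\min(k,l). \]
These indices form $ab$ inversions with each other. Each of the $n-k-l$ middle indices forms at least one more with one of them. So the number of inversions is at least
\[ \min(k,l)+n-k-l=n-\max(k,l)\geq n-\max(n_+,n_-). \]
The last sentence of the theorem follows from Theorem~\ref{thm:main}, whose proof is completed below.
\end{proof}

Next we examine the case $c=1$. Write $s_\alpha$ for the reflection in a root $\alpha$. For simple $\alpha$, write $\omega_\alpha$ for the fundamental weights, dual to the simple coroots.

\begin{lem}\label{lem:c-one}
Suppose that $c=1$. Then there are an index $i$ and a simple root $\alpha$ with $\ell(s_\alpha\mu_i)=1$ and
\begin{equation}\label{eq:c-one}
(s_\alpha\mu_i)(\lambda)=\mu_i(\lambda)-\langle\mu_i,\alpha^\vee\rangle\,\alpha(\lambda)<0.
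\end{equation}
The simple factor of $\fg$ to which $\alpha$ belongs is $\mathfrak{sl}_n(\RR)$ for some $n\geq2$, and $\alpha$ is an end of its Dynkin diagram.
\end{lem}
\begin{proof}
Take $\eta\in W\mu_i$ with $\ell(\eta)=1$ and $\eta(\lambda)<0$. Since $\eta$ is not dominant, the unique positive root $\alpha$ with $(\eta,\alpha)<0$ is simple. Also $m_\alpha=1$, and $2\alpha$ is not a root. The reflection $s_\alpha$ permutes the other positive roots, so $s_\alpha\eta$ is dominant and equals $\mu_i$. This gives \eqref{eq:c-one}.

Fundamental weights are nonnegative combinations of simple roots. Let $k_\alpha$ be the coefficient of $\alpha$ in $\omega_\alpha$. Since $\mu_i$ and $\lambda$ are dominant,
\[ \mu_i(\lambda)\geq\langle\mu_i,\alpha^\vee\rangle\,\omega_\alpha(\lambda)\geq\langle\mu_i,\alpha^\vee\rangle\,k_\alpha\,\alpha(\lambda). \]
Hence $k_\alpha<1$. The numbers $k_\alpha$ are the diagonal entries of the inverse Cartan matrix of the system of indivisible roots. By the tables in \cite{bourbaki}, they are at least $1$ except at the ends of a diagram of type $A_{n-1}$. The case $BC_1$ does not occur, because $2\alpha$ is not a root. So the real root system of the factor is $A_{n-1}$. All its roots are conjugate to $\alpha$ and have multiplicity one, and therefore the factor is $\mathfrak{sl}_n(\RR)$.
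\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part (2), for $c=1$]
Take $i$ and $\alpha$ from Lemma~\ref{lem:c-one}, and omit $i$ from the notation. Let $G$ act on $\PP(\RR^n)$ through the factor $PSL_n(\RR)$. Choose this identification so that $\fa$ acts diagonally, the positive roots are upper triangular, and $\alpha$ is the first simple root.

By \eqref{eq:c-one} we have $(\mu,\alpha)>0$, so the stabilizer of $[u_\mu]$ fixes the first coordinate axis. Thus there is an equivariant submersion $\pi:F\to\PP(\RR^n)$ sending $[u_\mu]$ to this axis. Let $J\subset\PP(\RR^n)$ be the hyperplane on which the first coordinate vanishes. Then $\pi^{-1}(J)$ is an $N^-$-invariant hypersurface, and hence a union of cells.

Every cell of codimension one contains a point $[u_{s_\beta\mu}]$ with $\beta$ simple. For $\beta\neq\alpha$ the reflection $s_\beta$ fixes the first axis, so this point is not in $\pi^{-1}(J)$. Hence the cell of $s_\alpha\mu$ is dense in $\pi^{-1}(J)$. By \eqref{eq:c-one}, we get $\pi^{-1}(J)\subset Y$.

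Let $\psi(g)=g^{-1}J$, a point of the dual projective space. If $g\Gamma\in B^+$, then by \eqref{eq:avoid} the hyperplane $\psi(g)$ misses the dense set $\mathcal{D}=\{\pi([v]):v\in\Lambda\}$. The hyperplanes which miss $\mathcal{D}$ form a totally disconnected set. Indeed, let $\xi_1,\xi_2$ be independent linear forms defining two of them. By density there are $[y],[y']\in\mathcal{D}$ with
\[ \xi_1(y)\xi_1(y')>0>\xi_2(y)\xi_2(y'), \]
and the sign of $\xi(y)\xi(y')$ is a continuous function on the set in question.

Consequently $\psi$ is constant along any lift to $G$ of a path in $B^+$. Every path component of $\cB$ therefore lies in the projection of a fiber of $\psi$, which has Hausdorff dimension less than $\dim X$. By the theorem of Kleinbock and Margulis, countably many such sets cannot cover $B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
By Theorem~\ref{thm:main}, the first claim is that $c=1$ exactly in cases i) and ii). In case i) this is immediate from Lemma~\ref{lem:formula}. In case ii) it follows from Theorem~\ref{thm:sln}, since commensurable lattices have the same rational parabolic subgroups.

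Conversely, let $c=1$. By Lemma~\ref{lem:c-one} we have $\fg=\mathfrak{sl}_n(\RR)$, and we may assume that $n\geq3$ and $\alpha(\lambda)=\lambda_1-\lambda_2$. The lattice $\Gamma$ comes from a $\QQ$-form $\bG$ of $PGL_n$, and we use the classification of these forms \cite{tits}. Put $m=\langle\mu_i,\alpha^\vee\rangle$, which is positive by \eqref{eq:c-one}.

If $\bG$ is an outer form, then the type of $Q_i$ is invariant under the symmetry of the Dynkin diagram, and so is $\mu_i$. The first and the last fundamental weight then both occur in $\mu_i$ with coefficient $m$. Thus
\[ \mu_i(\lambda)\geq m(\lambda_1-\lambda_n)\geq m\,\alpha(\lambda), \]
which contradicts \eqref{eq:c-one}.

So $\bG$ is the projective linear group over a central division algebra over $\QQ$, say of degree $e$. Its maximal rational parabolic subgroups stabilize subspaces of $\RR^n$ whose dimension is divisible by $e$. As $m>0$, the group $Q_i$ stabilizes a line. Hence $e=1$ and $\bG\cong PGL_n$ over $\QQ$. Theorem~\ref{thm:sln} now shows that we are in case ii).

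\smallskip
It remains to treat the types $B_d$, $C_d$ and $BC_d$. In the usual coordinates, the positive roots include all $e_j\pm e_k$ with $j<k$ and a multiple of each $e_j$. The entries of $\lambda$ are nonincreasing and nonnegative, and $\mu_i$ is a nonnegative combination of the weights $e_1+\dots+e_k$.

Let $\eta=w\mu_i$ with $\eta(\lambda)<0$. Then some $\omega=e_1+\dots+e_k$ occurs in $\mu_i$ with positive coefficient and satisfies $(w\omega)(\lambda)<0$. If $(w\omega,\beta)<0$, then $w^{-1}\beta$ is a negative root, and so $(\eta,\beta)<0$. Hence $\ell(\eta)\geq\ell(w\omega)$.

The entries of $w\omega$ are $0$ or $\pm1$. By summation by parts, one of its initial sums is negative. Let $j$ be the first index at which this happens. Then entry $j$ is $-1$, and it is preceded by $s$ entries $+1$, by $s$ entries $-1$ and by $z$ entries $0$, where $2s+z=j-1$. The following positive roots pair negatively with $w\omega$:
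\begin{itemize}
\item for each $k>j$, at least one of $e_j\pm e_k$;
\item for each $k<j$ with entry $0$ or $-1$, the root $e_k+e_j$;
\item for each $k\leq j$ with entry $-1$, a multiple of $e_k$.
\end{itemize}
These are at least $(d-j)+(s+z)+(s+1)=d$ roots, so $c\geq d$.
\end{proof}

\begin{example}
Two more cases can be read off from Lemma~\ref{lem:formula}.
\begin{enumerate}
\item If $G$ has real rank one, then $c=\dim(G/K)-1$.
\item Let $\Gamma$ be a Hilbert modular group in $SL_2(\RR)^d$, and let $\lambda$ have components $\diag(l_j,-l_j)$ with $l_j\geq0$. Then $c$ is the smallest number of the $l_j$ whose sum exceeds $\frac12\sum_jl_j$. So $B$ is path-connected if and only if no $l_j$ exceeds the sum of the others.
\end{enumerate}
\end{example}

\end{document}
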